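\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Inverse limit stability and Axiom A for endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37C20; Secondary 37D20, 37C50.}

\keywords{Endomorphisms; inverse limit stability; Axiom A; shadowing.}

\begin{abstract}
An endomorphism of a closed manifold is inverse limit stable if the shift on its space of orbits is conjugate to the corresponding shift of every $C^1$-close map. We prove that every such endomorphism satisfies Axiom A, with no restriction on its critical points. This completes the proof of the $C^1$ stability conjecture for endomorphisms, as formulated by Berger and Rovella.
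\end{abstract}

\maketitle

\section{Introduction}

For invertible systems, $C^1$ structural stability is well understood. A diffeomorphism is stable exactly when it satisfies Axiom A and the strong transversality condition. Sufficiency is due to Robbin and Robinson \cite{Rb,Rs}, and the hard part of necessity to Ma\~n\'e \cite{M2}. Hayashi \cite{H} proved necessity for flows.

For non-invertible maps the classical notion of stability is too rigid. Even an Anosov endomorphism is unstable unless it is invertible or expanding \cite{MP,P}. What survives a perturbation is the dynamics on the space of full orbits, that is, on the inverse limit \cite{P,Q}.

Berger and Rovella \cite{BR} conjectured that an endomorphism is $C^1$ inverse limit stable if and only if it satisfies Axiom A and the strong transversality condition. They proved that a stable Axiom A map satisfies the transversality condition. Berger and Kocsard \cite{BK} then proved that the two conditions are sufficient. It remained to show that stability implies Axiom A.

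The closest earlier result in this direction is due to Aoki, Moriyasu and Sumi \cite{AMS}. They obtained Axiom A when, robustly, all periodic points are hyperbolic and all nonwandering critical points are sinks. This settles the conjecture for covering maps \cite{BK}. However, a stable map can be robustly transitive and have a persistent critical set \cite{BR}, so critical points cannot be perturbed away.

In this paper we prove that every inverse limit stable endomorphism satisfies Axiom A. The conjecture follows.

One step of the proof parallels the work of Gan, Li and Tikhomirov \cite{GLT} on vector fields with robust shadowing. There the star condition leaves a single obstruction, a singularity accumulated by periodic orbits. They turn it into a connection and exhibit a pseudo orbit with one jump that cannot be shadowed. Its past forces a shadowing orbit into a thin cone, and its future forces that orbit into a stable manifold which misses the cone. Here the singularity is replaced by a hyperbolic set accumulated by periodic orbits of another index. A Baire argument extracts a form of shadowing from stability, and a one-jump obstruction of the same kind applies (Section \ref{secKey}). We know of no connecting lemma for maps with critical points, and we do not use one.

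Several other steps adapt classical arguments, which we prove again because of the critical points. Lemma \ref{lem.linear} is a non-invertible version of a lemma of Ma\~n\'e \cite{M1}. Lemma \ref{lem.expand} follows Liao \cite{L} and Ma\~n\'e \cite{M2}, and the counting of deep visits in Section \ref{secKey} is modelled on \cite{M3}. The closing lemma of Section \ref{secModel} combines the methods of Pugh \cite{Pu} and Ma\~n\'e \cite{M1} with Wen's use of the tree of preimages \cite{W} (see also \cite{Mo}). The idea of controlling that tree by genericity is due to Rovella and Sambarino \cite{RS}.

Section \ref{secDef} contains the definitions and the main result. Section \ref{secStar} develops the consequences of the star condition. In Section \ref{secProof} we deduce the theorem from the key Lemma \ref{lem.main} and a closing lemma. These are proved in Sections \ref{secKey} and \ref{secModel} respectively.

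\section{Definitions and main results}\label{secDef}

Let $M$ be a closed Riemannian manifold of dimension $d$, and let $\End^r(M)$ be the space of $C^r$ maps $M\to M$. An \emph{orbit} of $g\in\End^1(M)$ is a sequence $x=(x_k)_{k\in\mathbb Z}$ with $g(x_k)=x_{k+1}$. The orbits form a compact set $M_g\subset M^{\mathbb Z}$, on which the shift $\sigma$ is a homeomorphism. Put $\pi(x)=x_0$. A \emph{$\delta$-pseudo orbit} is a finite or infinite sequence with $\dist(g(x_k),x_{k+1})\le\delta$.

A map $f$ is \emph{inverse limit stable} if it has a neighborhood $\U\subset\End^1(M)$ such that, for each $g\in\U$, some homeomorphism $M_f\to M_g$ commutes with $\sigma$. This conjugacy is not required to be close to the identity.

Let $\Lambda\subset M_g$ be compact and invariant. A \emph{splitting of index $u$} over $\Lambda$ is a continuous decomposition $T_{x_0}M=E(x)\oplus F(x)$ with $\dim F=u$, such that $Dg$ maps $E(x)$ into $E(\sigma x)$ and maps $F(x)$ isomorphically onto $F(\sigma x)$. The set $\Lambda$ is \emph{hyperbolic} of index $u$ if for some such splitting and some $n$,
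$$
\|Dg^n|_{E}\|<1,\qquad \|(Dg^n|_{F})^{-1}\|<1\qquad\text{on }\Lambda .
$$
Thus the index is the \emph{unstable} dimension. Finite unions of hyperbolic sets are also called hyperbolic.

The map $f$ satisfies \emph{Axiom A} if its periodic points are dense in the nonwandering set $\Omega(f)$ and the orbits contained in $\Omega(f)$ form a hyperbolic set. It then satisfies the \emph{strong transversality condition} if the restriction of each $f^n$, $n\ge0$, to each local unstable manifold of this set is transverse to each local stable manifold.

Our main result is the following.

\begin{thm}\label{thm.main}
Every inverse limit stable $f\in\End^1(M)$ satisfies Axiom A. Moreover, $\Omega(f)$ is the chain recurrent set of $f$.
\end{thm}

By \cite{BR}, an inverse limit stable Axiom A map satisfies the strong transversality condition. By \cite{BK}, an Axiom A map satisfying that condition is inverse limit stable. Hence we obtain the full conjecture.

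\begin{thm}\label{thm.conj}
A $C^1$ endomorphism of a closed manifold is inverse limit stable if and only if it satisfies Axiom A and the strong transversality condition.
\end{thm}

From now on $f$ is inverse limit stable, and $\U$ is an open neighborhood of $f$ as in the definition. The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Star endomorphisms}\label{secStar}

We first check that $f$ satisfies the star condition.

\begin{lem}\label{lem.star}
All periodic orbits of maps in $\U$ are hyperbolic, and the conjugacies preserve their indices. Each $g\in\U$ has a neighborhood $\U_0$ and a constant $\eta>0$ with the following property. Along a periodic orbit of $g'\in\U_0$ of least period $\tau$, every $\tau$-periodic sequence of linear maps within distance $\eta$ of $Dg'$ is hyperbolic.
\end{lem}

\begin{proof}
Franks' construction \cite{F} does not use invertibility. It realizes such a sequence by a map in $\U$ which is linear, in exponential charts, near the orbit. If the product over a period has an eigenvalue of modulus one, a further small change makes it a root of unity. Then some iterate has infinitely many fixed points. This is impossible, because $\U$ contains a map whose periodic points are all hyperbolic \cite{S}.

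The unstable set in $M_g$ of a periodic orbit of index $u$ is a countable union of compact $u$-discs. So $u$ is its topological dimension, which a conjugacy preserves.
\end{proof}

\begin{lem}\label{lem.linear}
Given $L\ge1$ and $\eta\in(0,1)$, there are $m,\tau_0\in\mathbb N$ and $c_0,\lambda>0$ with the following property. Let $(A_k)$ be a $\tau$-periodic sequence of linear maps between $d$-dimensional Euclidean spaces, with $\tau\ge\tau_0$ and $\|A_k\|\le L$. Suppose that all its $\tau$-periodic $\eta$-perturbations are hyperbolic. Let $E_k,F_k$ be its stable and unstable spaces, and put $A_k^m=A_{k+m-1}\cdots A_k$. Then:
\begin{enumerate}
\item $\angle(E_k,F_k)\ge c_0$ and $\|(A_k|_{F_k})^{-1}\|\le1/\eta$;
\item $\|A^m_k|_{E_k}\|\,\|(A^m_k|_{F_k})^{-1}\|\le1/2$;
\item the averages over $k$ of $\log\max\{\|A^m_k|_{E_k}\|,c_0^m\}$ and of $\log\|(A^m_k|_{F_k})^{-1}\|$ are at most $-\lambda m$.
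\end{enumerate}
\end{lem}

\begin{proof}
A perturbation of $A_k|_{E_k}$ extends by zero on $E_k^\perp$. Hence, by continuity, all $\eta$-perturbations of $(A_k|_{E_k})$ are contracting, in the sense that their product over a period has spectral radius less than one. Likewise all $\eta$-perturbations of $(A_k|_{F_k})$ are expanding. In particular they are invertible, which gives the second bound in (1).

Let $(C_k)$ be either $(A_k|_{E_k})$ or the reversed sequence of the inverses $(A_k|_{F_k})^{-1}$. It is bounded by $L_1=\max\{L,1/\eta\}$, and its $2\kappa$-perturbations are contracting for some $\kappa=\kappa(L,\eta)\in(0,1)$. Put $\theta=\kappa/L_1$. Mark $n\ge1$ indices in a period. Let $B_i$ be the product of the $\ell_i\ge0$ maps lying strictly between the $i$-th mark and the next one. We claim that
\begin{equation}\label{eq.trace}
\prod_{i=1}^n\kappa(1+\theta)^{\ell_i}\|B_i\|\le d .
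\end{equation}
We may assume that no $B_i$ is zero. Take unit vectors $v_i$ with $|B_iv_i|=\|B_i\|$. Let $R_i$ be the map of rank one and norm one that sends $B_{i-1}v_{i-1}/\|B_{i-1}\|$ to $v_i$. Multiply every $C_k$ by $1+\theta$, and add $z_i\kappa R_i$ at the $i$-th mark, where $z_i=\pm1$. The trace of the product over a period has modulus at most $d$. It is affine in each $z_i$, and its coefficient of $z_1\cdots z_n$ is the left side of \eqref{eq.trace}. Averaging over the signs proves the claim.

Cut a period into $\lfloor\tau/m\rfloor$ blocks of length $m$ and a remainder. Mark the whole remainder. In each block mark either the first index or all indices, whichever gives the larger factor in \eqref{eq.trace}. If $c_0\le\kappa/(1+\theta)$, this factor is at least
$$
\kappa L_1^{-1}(1+\theta)^{m-1}\max\{\|C_k^m\|,c_0^m\}.
$$
Averaging over the starting point gives (3), with $\lambda=\frac12\log(1+\theta)$, for every large $m$ and $\tau\ge\tau_0(m)$.

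Let $A=A_0^\tau$. Taking $n=1$ in \eqref{eq.trace} shows that $\|A|_{E_0}\|$ and $\|(A|_{F_0})^{-1}\|$ tend to zero uniformly as $\tau\to\infty$. For unit vectors $e\in E_0$ and $e'\in F_0$, the vector $v=(A-I)^{-1}(e-e')$ is therefore close to $-e$, and $Av=v+e-e'$. If $|e-e'|$ were small, we would have $(I+R)Av=v$ with $\|R\|\le4|e-e'|$. Replacing $A_{-1}$ by $(I+R)A_{-1}$ would then destroy hyperbolicity. This proves (1). The same argument gives a uniform angle bound for all $\eta/2$-perturbations of $(A_k)$.

Suppose that (2) fails at $k=0$, so that $|A_0^me|>|A_0^me'|/2$ for some $e,e'$ as above. Take $R$ of bounded norm with $R|_{E_0}=0$, $R(F_0)\subset E_0$ and $Re'=e$. Multiply each $A_k|_{E_k}$ by $1+\e$, keeping $A_k|_{F_k}$, and then compose the map at time $-1$ with $I+\e R$. For a small $\e=\e(L,\eta)$ this is an $\eta/2$-perturbation with the same stable spaces. Its unstable space at time $0$ is the graph of a map $\Gamma:F_0\to E_0$ satisfying
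$$
\Gamma=\e R|_{F_0}+(1+\e)^\tau A\,\Gamma\,(A|_{F_0})^{-1}.
$$
Hence $\Gamma-\e R|_{F_0}\to0$ as $\tau\to\infty$. At time $m$ the unstable space contains $A_0^me'+(1+\e)^mA_0^m\Gamma e'$. Since $|A_0^me'|\ge\eta^m$, for large $\tau$ this vector makes an angle $O(\e^{-1}(1+\e)^{-m})$ with $E_m$. For large $m$ this contradicts the angle bound.
\end{proof}

Let $P_u(g)$ be the closure in $M_g$ of the periodic orbits of index $u$. We write $S_nb=\sum_{k=0}^{n-1}b\circ\sigma^k$.

\begin{lem}\label{lem.split}
Let $g\in\U$. There are $\lambda>0$, compact invariant sets $P_u^*\supset P_u(g)$ with splittings of index $u$, and continuous functions $a_u,b_u$ on $P_u^*$, such that:
\begin{enumerate}
\item $\|Dg^n|_E\|\le Ce^{S_nb_u}$, $\|(Dg^n|_F)^{-1}\|\le Ce^{-S_na_u}$, and $a_u-b_u\ge2\lambda$;
\item if $\mu$ is a periodic measure of $g$ of index $u$, or a limit of periodic measures of index $u$ of maps $g_j\to g$ with periods tending to infinity, then $\mu(P_u^*)=1$, $\int b_u\,d\mu\le-\lambda$ and $\int a_u\,d\mu\ge\lambda$;
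\item $b_u\le b_{u'}$ on $P_u^*\cap P_{u'}^*$ whenever $u'\le u$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemmas \ref{lem.star} and \ref{lem.linear}. Replace $m$ by a multiple and decrease $c_0,\lambda$, so that the estimates also hold on the finitely many orbits of $g$ of period less than $\tau_0$. We also arrange that $c_0\le\eta e^{-2\lambda}$ and $e^{2\lambda m}\le2$.

Let $P_u^*$ consist of the limits in $M^{\mathbb Z}$ of periodic orbits of index $u$ of maps $g_j\to g$, where either $g_j=g$ or the period is at least $\tau_0$. Estimates (1) and (2) of Lemma \ref{lem.linear} pass to any limit of their splittings. They determine a splitting along an orbit uniquely. So the splittings converge, and the limit is continuous. Put
$$
b_u=\tfrac1m\log\max\{\|Dg^m|_E\|,c_0^m\},\qquad a_u=-\tfrac1m\log\|(Dg^m|_F)^{-1}\|,
$$
and let $a_0$ be a large constant. Item (1) follows from submultiplicativity, averaged over the $m$ ways of cutting a segment into blocks. Item (2) is the limit of Lemma \ref{lem.linear}(3). Finally, a vector outside $E$ grows exponentially faster than any vector in $E$. So the spaces $E$ of different indices are nested, which gives (3).
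\end{proof}

We use the following standard properties of a hyperbolic set $\Lambda$ of index $u$ of an endomorphism $g$; see \cite{BR,P,Q,Ru}. They hold in a small compact neighborhood $V^+$ of $\pi(\Lambda)$, for all small $\delta$.

\begin{itemize}
\item[(H1)] Along $\delta$-pseudo orbits in $V^+$, the derivative has a uniform exponential dichotomy with $u$ unstable directions. Each of them is $C\delta$-shadowed by a true orbit segment, which is periodic of index $u$ if the pseudo orbit is periodic. Two orbit segments in $V^+$ that are $\delta$-close on $[-n,n]$ are $Ce^{-cn}$-close at time $0$.
\item[(H2)] Suppose that $\Lambda$ is \emph{locally maximal}, that is, it contains all orbits lying in $V^+$. Then every bi-infinite $\delta$-pseudo orbit in $V^+$ lies within $C\delta$ of $\pi(\Lambda)$. An orbit segment $x_{-n},\dots,x_n$ in $V^+$ satisfies $\dist(x_0,\pi(\Lambda))\le Ce^{-cn}$. For $g'$ near $g$, the orbits of $g'$ in $V^+$ form a hyperbolic set, the \emph{continuation} of $\Lambda$, and it is conjugate to $\Lambda$ by a map close to the identity.
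\item[(H3)] If moreover periodic orbits are dense in $\Lambda$, then $\Lambda$ has finitely many chain components, and every ergodic measure on $\Lambda$ is a limit of periodic measures on $\Lambda$.
\end{itemize}

We shall often move the image of one point by a distance $\rho$, using a bump function on a ball of radius $r\gg\rho$. Such a perturbation has $C^1$ size $O(\rho/r)$.

\begin{lem}\label{lem.transfer}
Suppose that $P_u(g)$ is hyperbolic for some $g\in\U$. Then it is locally maximal, and $P_u(g')$ is its continuation for $g'$ near $g$. Moreover, $P_u(g')$ is hyperbolic for every $g'\in\U$.
\end{lem}

\begin{proof}
An orbit that stays near $\pi(P_u(g))$ is close to a pseudo orbit made of periodic points of index $u$. Any finite piece of this pseudo orbit can be closed up by returning along the same periodic orbits. By (H1), the given orbit is a limit of periodic orbits of index $u$. This proves local maximality.

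Join a nearby $g'$ to $g$ by a short path. By Lemma \ref{lem.star}, each periodic orbit of $g'$ of index $u$ continues along the whole path, with constant index. It ends in $P_u(g)$, and by (H2) it never reaches the boundary of $V^+$. Hence $P_u(g')$ is the continuation of $P_u(g)$.

For any $g'\in\U$, a conjugacy maps $P_u(g)$ onto $P_u(g')$. By (H3), every ergodic measure on $P_u(g')$ is therefore a limit of periodic measures of $g'$ of index $u$. So the inequalities of Lemma \ref{lem.split}(2), applied to $g'$, hold for all invariant measures on $P_u(g')$. This implies hyperbolicity.
\end{proof}

Suppose that $P_u(g)$ is hyperbolic for all $u\ge u_0$. Let $K$ be the union of these sets, and let $K_1,\dots,K_s$ be its chain components. We write $K_i\to K_j$ if some orbit not in $K$ has its $\alpha$-limit set in $K_i$ and its $\omega$-limit set in $K_j$. Fix compact neighborhoods $V_i\subset\operatorname{int}V_i^+$ of $\pi(K_i)$. We take them so small that (H1) and (H2) hold, and that $V_i^+\cup g(V_i^+)$ misses $V_j^+$ for $i\ne j$. Put $V=\bigcup V_i$ and $V^+=\bigcup V_i^+$.

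\begin{lem}\label{lem.cycle}
The relation $\to$ has no cycles, including cycles of length one.
\end{lem}

\begin{proof}
Suppose that orbits $y^1,\dots,y^n$ realize a cycle $K_1\to\dots\to K_n\to K_1$ through distinct components. Each $y^i$ leaves $V$. Let $t_i$ be the last time at which it is outside $V$, and let $s_i<t_i$ be a time up to which it stays in $V_i$. The $2n$ points $y^i_{s_i}$, $y^i_{t_i}$ are not in $\pi(K)$, and each occurs only once along these orbits. So they are isolated in the compact set formed by $\pi(K)$ and the $n$ orbits.

Given $\rho>0$, join $y^{i-1}_{t_{i-1}+1}$ to $y^i_{s_i}$ by a $\rho$-pseudo orbit which follows $y^{i-1}$, then stays in $\pi(K_i)$, and then follows $y^i$. Replace it by a shadowing segment. Together with the pieces $(y^i_k)_{s_i<k\le t_i}$, these segments form a periodic pseudo orbit with $2n$ jumps of size $O(\rho)$. Each jump starts at a point whose distance to all the other points is bounded below independently of $\rho$. Hence a perturbation of $C^1$ size $O(\rho)$ turns it into a periodic orbit, and this orbit leaves $V$.

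Let $\rho\to0$, and make the stay near $K_1$ so long that the periodic measures converge to a measure on $K_1$. By Lemma \ref{lem.split}(1) and (2), these periodic orbits eventually have the index of $K_1$. This contradicts Lemma \ref{lem.transfer}.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{secProof}

We prove that the sets $P_u$ are hyperbolic by downward induction on $u$. The heart of the argument is the next lemma, proved in Section \ref{secKey}.

\begin{lem}\label{lem.main}
Suppose that $P_{u'}(g)$ is hyperbolic for all $u'>u$ and all $g\in\U$. Then there is $g\in\U$ such that $E$ is uniformly contracted on $P_u(g)$.
\end{lem}

We also need a closing lemma that allows critical points. It is proved in Section \ref{secModel}.

\begin{lem}\label{lem.closing}
There is a residual set $\mathcal R\subset\End^\infty(M)$ such that every $g\in\mathcal R$ has the following properties.
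\begin{enumerate}
\item Every non-atomic ergodic measure on $M_g$ is a limit of periodic measures of maps converging to $g$ in the $C^1$ topology.
\item If $y$ belongs to an $\alpha$- or $\omega$-limit set in $M_g$ and $y_0$ is not periodic, then, for all large $n$, the point $y_{-n}$ is a limit of periodic points of such maps.
\end{enumerate}
\end{lem}

Once $E$ is contracted, the expansion of $F$ requires no perturbation.

\begin{lem}\label{lem.expand}
If $g\in\U$ and $E$ is uniformly contracted on $P_u(g)$, then $P_u(g)$ is hyperbolic.
\end{lem}

\begin{proof}
Assume $u>0$. Let $C_0$ be the constant in Lemma \ref{lem.split}(1). Put $G=g^n$ and $\alpha=S_na_u-\log C_0-\lambda n/2$. For large $n$,
\begin{equation}\label{eq.rates}
\|(DG|_F)^{-1}\|\le\tfrac12e^{-\alpha},\qquad \|DG|_E\|\le\tfrac12\min\{1,e^{\alpha}\},
\end{equation}
and $\alpha$ has positive average along each periodic $\sigma^n$-orbit of index $u$. Let $\alpha_k$ be the values of $\alpha$ along such an orbit, and set
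$$
r_k=\exp\Big(\min_{j\ge0}\sum_{i=k-j}^{k-1}\alpha_i\Big).
$$
Then $r_{k+1}=\min\{1,r_ke^{\alpha_k}\}$, the ratios $r_k/r_{k+1}$ are uniformly bounded, and $r_k=1$ for some $k$. By \eqref{eq.rates}, in the norms $|\cdot|/r_k$ each step contracts $E$ and expands $F$ by a factor of at least $2$.

If the $r_k$ are bounded away from zero, uniformly over these orbits, then $F$ is uniformly expanded on them and hence on $P_u(g)$.

Otherwise there are pieces of periodic orbits, running from $x^j$ to $y^j$, whose lengths tend to infinity and on which $r_k=1$ only at the two ends. The sum of $\alpha$ along each piece is at most $\max\alpha$. Hence, if $n$ was chosen large, the average of $a_u$ along the pieces is eventually at most $3\lambda/4$. We may assume that $x^j$ and $y^j$ converge. Fix a large $j_0$. For $j\gg j_0$, follow the piece from $x^j$ to $y^j$, jump to $y^{j_0}$, follow its periodic orbit to $x^{j_0}$, and jump back to $x^j$.

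The two jumps are small in $M_g$ and occur where $r_k=1$. In the norms $|\cdot|/r_k$ we therefore have a periodic pseudo orbit of a uniformly hyperbolic sequence of maps, with small errors and small nonlinear terms. The contraction principle gives a periodic orbit of $g$ of index $u$ uniformly close to it. The average of $a_u$ on this orbit is less than $\lambda$, contrary to Lemma \ref{lem.split}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Lemmas \ref{lem.main}, \ref{lem.expand} and \ref{lem.transfer}, and by induction from $u=d$, the set $P_u(g)$ is hyperbolic for every $u$ and every $g\in\U$. Let $K(g)=\bigcup_uP_u(g)$, and take $g\in\U\cap\mathcal R$.

Suppose that a point $y$ of some $\alpha$- or $\omega$-limit set is not in $K(g)$. By local maximality, after a shift we have $y_0\notin\pi(K(g))$. Then $y_0$ is not periodic, and $y_{-n}\notin\pi(K(g))$ for all $n\ge0$. But by Lemma \ref{lem.transfer}, the periodic points of maps converging to $g$ accumulate only on $\pi(K(g))$. This contradicts Lemma \ref{lem.closing}(2).

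So all limit sets lie in $K(g)$, whose components are isolated and have no cycles by Lemma \ref{lem.cycle}. These components therefore form a Morse decomposition, and $K(g)$ is the chain recurrent set of $\sigma|_{M_g}$ \cite{C}. By conjugacy, $K(f)$ is the chain recurrent set of $\sigma|_{M_f}$. Its projection is the chain recurrent set of $f$, so it contains $\Omega(f)$. Periodic points are dense in this projection, so it equals $\Omega(f)$. By local maximality, the orbits contained in it form the hyperbolic set $K(f)$.
\end{proof}

\section{Local linear model of a return}\label{secModel}

In this section we prove Lemma \ref{lem.closing}. We close an orbit by pushing it along its own past. The next lemma keeps these pushes inside a ball of a suitable norm.

\begin{lem}\label{lem.push}
Let $T_j:H_j\to H$, $j\ge1$, be surjective linear maps between Euclidean spaces, and let $\eta,\theta\in(0,1)$. There are $N$, $\gamma\in(0,1)$ and a norm $\|\cdot\|\le(\dim H)|\cdot|$ on $H$ with the following property. For each $v$ with $\|v\|=1$ there are $u_j\in H_j$, $1\le j\le N$, such that the points $p_j=\sum_{j<i\le N}T_iu_i$ satisfy
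$$
|p_0-v|\le\theta,\qquad \|p_0\|\le1-\gamma,\qquad \|p_j+T_jy\|\le1-\gamma\quad\text{whenever }|y|\le|u_j|/\eta .
$$
\end{lem}

\begin{proof}
We use induction on $\dim H$, the case $H=0$ being void. Along a subsequence, $T_jT_j^*/\|T_j\|^2$ converges to a symmetric map $B$ with range $H''\ne0$. Let $H'$ be the orthogonal complement of $H''$, and write $v=v'+v''$ accordingly. Apply the induction hypothesis, with $\theta/3$, to the projections of the $T_j$ to $H'$. We obtain $N'$, $\gamma'$ and $\|\cdot\|'$. Define
$$
\|v\|=\|v'\|'+|v''|/L,
$$
where $L\ge1$ is a large constant.

Let $\|v\|=1$ and $t=\|v'\|'$. Let $u_1,\dots,u_{N'}$ be the vectors given for $v'/t$, multiplied by $t$; they are zero if $t=0$. Put $q_j=\sum_{j<i\le N'}T_iu_i$. The point $q_0$, and the points $q_j+T_jy$ with $|y|\le|u_j|/\eta$, have $H'$-components of norm at most $(1-\gamma')t$. Their $H''$-components have length at most $C_1t$, where $C_1$ depends only on $T_1,\dots,T_{N'}$ and $\|\cdot\|'$. Take $L\ge4C_1/\gamma'$ and set
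$$
\kappa=\frac{\theta}{3L},\qquad 2\gamma=\min\{\gamma'/2,\kappa\},\qquad w=(1-\kappa)v''-q_0''\in H''.
$$
Then $|w+q_0-v|\le2\theta/3$. The points $w$, $w+q_0$ and $w+q_j+T_jy$ all have norm at most
$$
(1-\gamma'/2)t+(1-\kappa)|v''|/L\le1-2\gamma .
$$

It remains to travel from $0$ to approximately $w$, using indices larger than $N'$. Take $n$ indices far out in the subsequence, and for them put
$$
u_j=\frac{T_j^*(B|_{H''})^{-1}w}{n\|T_j\|^2}.
$$
Put $u_j=0$ for all other $j>N'$. As the chosen indices go to infinity, $T_ju_j\to w/n$. Moreover $\|T_j\||u_j|\le C/n$. Both statements are uniform in $v$. Choosing first $n$ and then the indices large enough, we keep the errors within the margins $\gamma$ and $\theta/3$.
\end{proof}

Call $z\in M$ \emph{regular} if it is not periodic and no point of $\bigcup_{n\ge1}g^{-n}(z)$ is critical. Let $W$ be a coordinate ball centered at $z$, and let $R\ge1$. An orbit segment $y_a,\dots,y_b$ is \emph{closable at scale $\rho>0$} if $|y_a-y_b|=\rho$, $B(y_b,R\rho)\subset W$, and
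$$
|y_k-y_l|\ge\rho/2\quad\text{whenever }a\le k<l<b\text{ and }y_k,y_l\in B(y_b,R\rho).
$$

\begin{lem}\label{lem.close}
Let $z$ be regular, and let $\N$ be a $C^1$ neighborhood of $g$. There are $W$, $R$ and $C$ with the following property. If $y_a,\dots,y_b$ is closable at scale $\rho$, then for some $e\in[a,b)$ with $|y_e-y_b|\le R\rho$, a map in $\N$ has a periodic orbit that is $C\rho$-close to $y_e,\dots,y_{b-1}$.
\end{lem}

\begin{proof}
We work in a fixed finite atlas. Take $\eta$ small in terms of $\N$, and put $\theta=\eta/(4d)$. For each infinite backward orbit $z,z_{-1},z_{-2},\dots$, apply Lemma \ref{lem.push} to $T_j=Dg^j(z_{-j})$. Its conclusion involves only an initial segment of this orbit. Since $z$ is regular, the tree of its preimages is finitely branching. By K\"onig's lemma, one value of $N$ and finitely many norms serve for all branches of length $N$. Choose $R$ so that $d|\cdot|\le(R-1)\|\cdot\|$ for all these norms.

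Take $W$ so small that $g^k(W)\cap W=\emptyset$ for $1\le k\le N$, and that every past of length $N$ of a point of $W$ follows one of the branches. We also require, for each branch, that the local inverses $\psi_j$ of $g^j$ on $W$ have disjoint images and satisfy
$$
|\psi_j(p)-\psi_j(p')-T_j^{-1}(p-p')|\le\tfrac12|T_j^{-1}(p-p')|.
$$

Use the branch followed by the past of $y_b$, and its norm. Among the points $y_k\in W$ with $a\le k<b$, let $y_e$ minimize $r=\|y_e-y_b\|$. Then $0<r\le d\rho$ and $b-e>N$. Apply Lemma \ref{lem.push} to $(y_e-y_b)/r$, multiply the result by $r$, and translate it by $y_b$. We obtain vectors $u_j$ and points $p_N=y_b,\dots,p_0$, with $p_{j-1}=p_j+T_ju_j$ and $|p_0-y_e|\le\eta\rho/4$.

Put $x_j=\psi_j(p_j)$ for $1\le j\le N$, and $x_0=p_0$. Let $B_j$ be the ball of radius $|u_j|/(2\eta)$ about $x_j$ for $j\ge1$, and let $B_0=B(p_0,\rho/4)$. For $j\ge1$, the set $g^j(B_j)$ lies in $\{p:\|p-y_b\|<r\}$. If $y_k\in B_j$ with $e<k<b-N$, then $y_{k+j}$ would contradict the minimality of $r$. No such $y_k$ lies in $B_0$ either, since it would be within $\rho/2$ of $y_e$.

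There is a map $h$, equal to the identity outside these disjoint balls and $O(\eta)$-close to it in $C^1$, such that $h(x_j)=\psi_j(p_{j-1})$ for $j\ge1$ and $h(x_0)=y_e$. Then $g\circ h\in\N$ has the periodic orbit
$$
x_0,\ y_{e+1},\ \dots,\ y_{b-N}=x_N,\ x_{N-1},\ \dots,\ x_1 .\qedhere
$$
\end{proof}

Closable segments are easy to find. Suppose that $y_a,\dots,y_b$ are distinct, and that $y_a,y_b$ lie well inside $W$ at a small distance $\rho$. If the segment is not closable, it has a proper subsegment whose ends lie in $B(y_b,R\rho)$ at distance less than $\rho/2$. Iterating, we obtain:
\begin{equation}\label{eq.select}
\begin{gathered}
\text{some subsegment }y_{a'},\dots,y_{b'}\text{ is closable at a scale at most }\rho,\\
\text{and }|y_{b'}-y_b|\le2R\rho .
\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem.closing}]
Consider $n$ distinct points which form a tree under $g$, and of which $d+1$ are critical. In the space of multijets this condition has codimension at least $(n-1)d+d+1>nd$. By the multijet transversality theorem \cite{GG}, it is not satisfied by any map in a residual set $\mathcal R\subset\End^\infty(M)$.

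Let $g\in\mathcal R$, and let $y\in M_g$ with $y_0$ not periodic. The tree of preimages of $y_0$ contains at most $d$ critical points. Hence $z=y_{-n}$ is regular for all large $n$.

If $y$ lies in a limit set, some orbit has two points arbitrarily close to $z$. Either they coincide, and are periodic for $g$, or \eqref{eq.select} and Lemma \ref{lem.close} apply. This proves (2).

Let $\mu$ be ergodic and non-atomic. By the above there is a regular point $z\in\pi(\supp\mu)$. Fix $\N$, and take $W$ and $R$ from Lemma \ref{lem.close}. Let $\Sigma_j$ be the Borel set of those $x\in M_g$ for which some segment $x_{-n},\dots,x_0$ is closable at a scale at most $\sqrt d/j$.

Cover a smaller concentric ball $W'$ by a grid of cubes of side $1/j$, and follow a typical orbit. By \eqref{eq.select}, between two consecutive visits to a cube there is a time at which the orbit is in $\Sigma_j$ and within $2R\sqrt d/j$ of that cube. Each time arises from a number of cubes bounded in terms of $R$ and $d$. By the ergodic theorem, $\mu(\Sigma_j)\ge c\,\mu(\pi^{-1}W')>0$ for all large $j$.

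So there is $x$, lying in infinitely many $\Sigma_j$, whose backward averages converge to $\mu$ and for which $x_0$ is not periodic. By Lemma \ref{lem.close}, maps in $\N$ have periodic orbits that are $o(1)$-close to segments $x_{-n},\dots,x_{-1}$ with $|x_{-n}-x_0|\to0$. Necessarily $n\to\infty$. Since $\N$ was arbitrary, this proves (1).
\end{proof}

\section{The proof of Lemma \ref{lem.main}}\label{secKey}

We begin with the substitute for the shadowing hypothesis of \cite{GLT}.

\begin{lem}\label{lem.persist}
Let $r=1$ or $r=\infty$. Every $g$ in a residual subset of $\U\cap\End^r(M)$ has the following property. For each $\e>0$ there is a $C^r$ neighborhood of $g$ such that, for every $g'$ in it, each orbit of $g$ is $\e$-close at all times to an orbit of $g'$.
\end{lem}

\begin{proof}
For each $g$ choose a conjugacy $H_g:M_f\to M_g$. The space $C^0(M_f,M)$ is separable, so it is a countable union of sets of diameter at most $\e$. Let $\mathcal S_n$ consist of those $g\in\U\cap\End^r(M)$ for which $\pi\circ H_g$ lies in the $n$-th set. If $g,g'\in\mathcal S_n$, then each orbit $H_g(x)$ is $\e$-close at all times to $H_{g'}(x)$. By compactness, the required conclusion also holds for $g\in\mathcal S_n$ and $g'\in\overline{\mathcal S_n}$. The sets $\mathcal S_n\setminus\operatorname{int}\overline{\mathcal S_n}$ are nowhere dense. We remove them for all $n$ and all rational $\e$.
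\end{proof}

Assume the hypothesis of Lemma \ref{lem.main}, and put $K=K(g)=\bigcup_{u'>u}P_{u'}(g)$. We first choose $g$. Let $g_0$ satisfy Lemma \ref{lem.persist} with $r=1$. For $g'$ near $g_0$, the components of $K(g')$ are the continuations of those of $K(g_0)$. An orbit realizing $K_i\to K_j$ for $g_0$ leaves $V^+$. An orbit of $g'$ close to it therefore realizes the same relation. Since $g_0$ and $g'$ are conjugate, they have the same number of related pairs. Thus the relation $\to$ is constant on a $C^1$ neighborhood $\U_1$ of $g_0$.

Fix $g\in\U_1\cap\mathcal R$ satisfying Lemma \ref{lem.persist} with $r=\infty$, and take $V$ and $V^+$ for this map. By Lemma \ref{lem.cycle}, we can number the components $K_1,\dots,K_s$ so that $K_i\to K_j$ implies $i<j$. Write $b=b_u$.

An ergodic measure $\mu$ on $P_u(g)$ is either periodic or, by Lemma \ref{lem.closing}, a limit of periodic measures of nearby maps. Let $u'$ be the index of these periodic orbits. If $u'>u$, then $\mu(K)=1$ by Lemma \ref{lem.transfer}. If $u'\le u$, then $\int b\,d\mu\le-\lambda$ by Lemma \ref{lem.split}(2) and (3). Hence every invariant probability $\nu$ on $P_u(g)$ satisfies
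\begin{equation}\label{eq.measure}
\int b\,d\nu\le-\lambda+C\nu(K).
\end{equation}
If $P_u(g)\cap K=\emptyset$, it follows that $E$ is uniformly contracted, and we are done. Suppose, for a contradiction, that these sets meet.

On $P_u(g)\cap K$, the space $E$ has larger dimension than the stable space of $K$. So $S_nb\ge-C$ there, for all $n$. Consequently, along periodic orbits of index $u$, the Birkhoff sums of $b+\lambda/2$ have arbitrarily large rises. These sums have negative drift, so they keep attaining new minima. After some of these minima they stay above the current minimum for an arbitrarily long time. Passing to a limit, we find $z\in P_u(g)$ such that
\begin{equation}\label{eq.pliss}
\sum_{k=-n}^{-1}b(\sigma^kz)\le-\frac{\lambda n}2,\qquad
\sum_{k=0}^{n-1}b(\sigma^kz)\ge-\frac{\lambda n}2\qquad\text{for all }n\ge1.
\end{equation}
In particular $z\notin K$. There are two cases.

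\smallskip
\noindent\emph{Case 1. $z_k\in V$ for all large $k$.}
\smallskip

After a shift we may assume that $z_k\in V$ for all $k\ge0$ and that $z_{-1}$ is not periodic. Indeed, if $z$ lands on a periodic orbit, we let $-1$ be the last time before it does so. The first inequality in \eqref{eq.pliss} still holds up to an additive constant.

Let $F=F(z)$, and let $E^s\subset T_{z_0}M$ be the stable space of the dichotomy along $(z_k)_{k\ge0}$. Its codimension is larger than $u$. We have $F\cap E^s=0$, since otherwise domination would give $E(z)\subset E^s$. Choose $v\notin F\oplus E^s$.

Fix a large $n$. Take a smooth bump function $\chi$, equal to $1$ near $z_{-1}$, whose support avoids $z_k$ for $|k|\le n$, $k\ne-1$. In the exponential chart at $z_0$, put $g_t=g+t\chi v$ with $t>0$. Then $z$ is a pseudo orbit of $g_t$ whose only jump for $|k|\le n$ is at $k=-1$. By Lemma \ref{lem.persist}, the map $g_t$ has an orbit $(\exp_{z_k}w_k)$ with $\e_t=\sup_k|w_k|\to0$ as $t\to0$. It satisfies
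$$
w_{k+1}=Dg(z_k)w_k+tv\,\mathbf 1_{\{k=-1\}}+h_k,\qquad |h_k|\le C\e_t|w_k|+Ct\,\mathbf 1_{\{|k|>n\}}.
$$

We use the following consequence of the variation of constants formula. Let $w$ be a bounded solution, on a half-line with endpoint $0$, of a linear equation with an exponential dichotomy. Suppose that the forcing term is at most $\e|w_k|+\delta$, with $\e$ small. Then $w_0$ lies within $C(\e|w_0|+\delta)$ of the unstable space if the half-line is negative, and of the stable space if it is positive.

On the negative half-line, replace $w_0$ by $w_0-tv$, and multiply $w_k$ by
$$
\exp\sum_{j=k}^{-1}\big(b(\sigma^jz)+\lambda/4\big)\le Ce^{-\lambda|k|/4}.
$$
By Lemma \ref{lem.split}(1), the rescaled equation has an exponential dichotomy with unstable space $F$. On the positive half-line, multiply $w_k$ by $e^{-ck}$, with $c$ small enough to preserve the dichotomy. We obtain
\begin{align*}
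\dist(w_0-tv,F)&\le C\big(\e_t|w_0-tv|+te^{-\lambda n/4}\big),\\
\dist(w_0,E^s)&\le C\big(\e_t|w_0|+te^{-cn}\big),
\end{align*}
with constants independent of $n$ and $t$. On the other hand, $F\cap E^s=0$ and $v\notin F\oplus E^s$. So the sum of the left sides is at least $c(|w_0|+t)$. For $n$ large and then $t$ small, this is a contradiction.

\smallskip
\noindent\emph{Case 2. $z_k\notin V$ for infinitely many $k>0$.}
\smallskip

By \eqref{eq.measure} and \eqref{eq.pliss}, every limit of the measures $\frac1T\sum_{k<T}\delta_{\sigma^kz}$ gives positive mass to $K$. We shall find one that does not.

Put $d_k=\dist(z_k,\pi(K))$. A \emph{visit} is a maximal interval of times $k\ge0$ during which $z_k\in V$. It is finite and takes place in a single $V_i$; we call $i$ its \emph{type}. Its \emph{depth} is the maximum of $-\log d_k$ over the visit. By (H2), a visit of depth at most $D$, where $D\ge1$, has length at most $CD$. The depths are unbounded, since the limit measures charge $K$. Put $q=s/(s+1)$, and fix $Q>1$ with $Qq<1$.

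\smallskip
\noindent\textbf{Claim.} \emph{Let $D$ be large. Suppose that a visit of type $i$ and a later visit of type $j$ both have depth at least $QD$, and that all visits between them have depth less than $D$. Then $i<j$.}
\smallskip

Put $\rho=e^{-QD}$, $r=e^{-D}$ and $r'=\sqrt{\rho r}$, so that $\rho\ll r'\ll r$. Choose times $k_0$ and $l_0$ in the two visits with $d_{k_0},d_{l_0}\le\rho$. Let $J$ consist of the times in $[k_0,l_0]$ that belong to these two visits. We add to $J$ the time just before the second visit if the orbit is then in $V^+$. For $k<l$ in $J$,
\begin{equation}\label{eq.sep}
\max\{d_k,d_l\}\le C\big(\dist(z_k,z_l)+\rho\big).
\end{equation}
Indeed, if $k$ and $l$ lie in the same one of the two intervals forming $J$, repeat $z_k,\dots,z_{l-1}$ periodically. Otherwise, extend $z_{k_0},\dots,z_{k-1},z_l,\dots,z_{l_0}$ at both ends by half-orbits in $\pi(K)$. In both cases (H2) gives \eqref{eq.sep}.

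Let $k_1$ be the first time after $k_0$ with $d_{k_1}>r'$, and let $l_1$ be the last time before $l_0$ with $d_{l_1}>r'$. Then $d_{k_1}\le Cr'$, so $k_1$ lies in the first visit and $k_1<l_1$. We check that $z_{k_1}$ and $z_{l_1}$ are at distance at least $cr'$ from every other $z_k$, $k\in[k_0,l_0]$.

If $z_k$ is that close to $z_{k_1}$, then $d_k<r$. Hence $k\in J$, contradicting \eqref{eq.sep}. If $z_k$ is that close to $z_{l_1}$, then $k\ne l_0$ and $d_{k+1}<r$. So each of $k$ and $l_1$ either lies in one of the two visits or immediately precedes the second. At least one of them lies in a visit. Hence both points are in $V^+$ and both times are in $J$. This again contradicts \eqref{eq.sep}.

Extend $z_{k_0},\dots,z_{k_1}$ backward by a half-orbit in $\pi(K_i)$, and extend $z_{l_1+1},\dots,z_{l_0}$ forward by a half-orbit in $\pi(K_j)$. By (H1), these are $C\rho$-shadowed by true half-orbits. Joining them by $z_{k_1+1},\dots,z_{l_1}$ gives a pseudo orbit with two jumps of size $O(\rho)$. Each jump starts at distance at least $cr'$ from all the other points. So a perturbation of $C^1$ size $O(\rho/r')$, which lies in $\U_1$ for large $D$, turns it into an orbit. This orbit comes from $V_i^+$, leaves $V$ and ends in $V_j^+$. Hence $K_i\to K_j$ for the perturbation, and therefore for $g$. The claim follows.

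\smallskip
Fix $D_0$ large and put $D_l=Q^lD_0$. The \emph{level} of a visit of depth at least $D_0$ is the largest $l$ for which its depth is at least $D_l$. Define a sequence of record visits, each being the first visit whose level exceeds that of the previous record. Their types cannot increase forever. So there are infinitely many pairs of successive records $A,B$ such that the type of $B$ is at most the type of $A$.

Fix such a pair. Let $h$ be the level of $A$, and let $T$ be the starting time of $B$. Let $n_l$ be the number of visits of level at least $l$ that start no later than $T$. By the claim, among any $s+1$ successive visits of level at least $l$, one has level exactly $l$. Thus $n_{l+1}-s\le q(n_l-s)$, and
\begin{equation}\label{eq.count}
n_l\le s+q^l(T+1).
\end{equation}
The claim also shows that, for each $l<h$, some visit between $A$ and $B$ has level exactly $l$. Otherwise the types would increase from $A$ to $B$. Hence $n_{h-s}\ge s+2$, and \eqref{eq.count} gives $T+1\ge q^{s-h}$. Since $Qq<1$, we have $Q^h=o(T)$ along these pairs.

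Every visit before $B$ has level at most $h$. So the time spent before $T$ in visits of level at least $l$ is at most
$$
\sum_{i=l}^{h}Cn_iD_{i+1}\le C'\big(Q^h+(Qq)^l(T+1)\big).
$$
Let $\nu$ be a limit of the empirical measures along these times $T$. Then $\nu(K)\le C'(Qq)^l$ for every $l$, so $\nu(K)=0$. This contradiction excludes Case 2 and proves Lemma \ref{lem.main}. \qed

\end{document}
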